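\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\1}{\mathbf 1}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Metastability for a planar SPDE with blow-up]{Critical noise and sharp metastability for a planar SPDE with blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{singular stochastic partial differential equations, blow-up, metastability, Gaussian multiplicative chaos}

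\begin{abstract}
We study the renormalized ignition equation $\p_tU=\Delta U+\lambda e^U+\ve\dot W$ in a planar domain, driven by space-time white noise. It is locally solvable for $\ve^2\le16\pi(3-2\sqrt2)$, endpoint included, and it explodes instantaneously in the rest of the range $\ve^2<16\pi$. For every fixed intensity below the threshold, the system is metastable as $\lambda\to0$. The mean explosion time is asymptotic to a constant times $\lambda^{-\theta}$, where $\theta$ is an explicit algebraic function of $\ve$ which differs from the Arrhenius exponent. The rescaled explosion time becomes exponential, and the blow-up set shrinks to an independent random point whose density is proportional to a power of the conformal radius.
\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded domain $D\subset\R^2$ with smooth boundary. For $\lambda,\ve>0$, our object of study is the process given formally by
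\begin{equation}\label{spde}
\left\{\begin{array}{rll}
\p_tU&=\Delta U+\lambda e^U+\ve\dot W&\quad t>0,\ x\in D\\
U(t,x)&=0&\quad t>0,\ x\in\p D\\
U(0,x)&=u(x).
\end{array}\right.
\end{equation}
Here $\dot W$ is space-time white noise, and $u$ is continuous and vanishes on $\p D$.

Without noise, \eqref{spde} is the Frank-Kamenetskii model of thermal explosion \cite{BE}. It is the gradient flow of
$$
S(U)=\int_D\Big[\frac12|\nabla U|^2-\lambda e^U\Big].
$$
For small $\lambda$ this potential has a well around a stable equilibrium close to $0$, whereas large data blow up in finite time. Noise can ignite the system even from the bottom of the well, and one would like to know when and where this happens.

In one dimension and for power sources, Fern\'andez Bonder and Groisman \cite{FBG} showed that white noise forces explosion. Groisman, Saglietti and Saintier \cite{GSS}, whose work is our starting point, established metastability for the source $U|U|^{p-1}$ with $1<p<5$. They proved that, as $\ve\to0$, the explosion time is asymptotically exponential and its logarithm follows the Arrhenius law. For double-well potentials, sharp asymptotics are available in one dimension \cite{Ba,BG,BD} and in two \cite{BDW}. In all these metastability results the noise vanishes, and the transition goes through a saddle point of the potential.

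In the plane, $U$ is only a distribution and $e^U$ must be renormalized. Put
$$
\gamma=\frac{\ve}{\sqrt{4\pi}},\qquad Q=\frac2\gamma+\frac\gamma2,\qquad\gamma_c=2\sqrt2-2 .
$$
Garban \cite{Ga} and Oh, Robert and Wang \cite{ORW} constructed local solutions on the torus for $\gamma<\gamma_c$, for either sign of the source. Garban asked whether $\gamma_c$ is a true critical value. For the absorbing sign it is not \cite{ORW,HKK}. For the sign in \eqref{spde}, we know of no earlier result for $\gamma\ge\gamma_c$, nor of any on the asymptotics of the explosion time.

We prove that $\gamma_c$ is the exact threshold for \eqref{spde}, and that solutions still exist at $\gamma_c$. For every fixed $\gamma<\gamma_c$ we then establish the following picture as $\lambda\to0$.
\begin{enumerate}
\item[i.] \textit{Thermalization}. For a long time the source is negligible, apart from a few short bursts, and $U$ follows the linear equation.
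\item[ii.] \textit{Nucleation}. Eventually the noise creates a microscopic hot spot which diffusion cannot disperse. The waiting time is exponential and of order $\lambda^{-\theta}$, where
\begin{equation}\label{theta}
\theta=\frac{Q+\sqrt{Q^2-8}}{\gamma}.
\end{equation}
\item[iii.] \textit{Runaway}. The solution explodes almost at once, and does so next to the hot spot.
\end{enumerate}

The exponent can be guessed as follows. Let $\gamma X_r$ be the linear solution averaged over a space-time box of size $r^2\times r\times r$, so that $X_r$ has variance about $\log(1/r)$. The box should ignite when $\lambda r^{\gamma Q}e^{\gamma X_r}$ exceeds a constant. There are $r^{-4}$ boxes per unit time, and optimizing over $r$ gives the rate $\lambda^\theta$. For comparison, the barrier of $S$ is $8\pi\log(1/\lambda)$ to leading order, so the Arrhenius law would predict the exponent $16\pi/\ve^2$. This is only the first term of $\theta=16\pi/\ve^2-1+O(\ve^2)$.

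Since the noise is not small, neither large deviations nor an expansion around a saddle can be used. We show instead that explosion is decided by whether a certain \emph{norm} of a Gaussian multiplicative chaos exceeds $1/\lambda$, and we compute the exact tail of this norm. Locating the blow-up set needs a further argument, because one must exclude that a fast combustion front carries the singularity away from the hot spot.

Several of our tools come from earlier work. Convexity of the set of solvable data and concave changes of unknown go back to \cite{BP,BCMR}. The tail computation combines the sojourn method of Berman \cite{Be} with the conditioning of Pickands \cite{Pi}, and its local limit is a parabolic analogue of the quantum cones of \cite{DMS}. Power tails of this kind are known for maxima on trees \cite{JO} and for the total mass of a chaos \cite{RV}. At $\gamma=\gamma_c$ we adapt the idea of A\"id\'ekon, Hu and Shi \cite{AHS} of counting visits along the rays of a branching random walk.

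Section \ref{defs} contains the definitions and statements. Section \ref{det} treats a deterministic equation weighted by a measure, and Section \ref{chaos} gives estimates on the chaos. The threshold is identified in Section \ref{crit}. We compute the probability of a nucleation in Section \ref{nuc} and deduce metastability in Section \ref{final}. Standard facts are gathered in an appendix.

\section{Definitions and results}\label{defs}

\subsection{The linear equation}

We write $z=(t,x)$ and $|z|=\max(|t|^{1/2},|x|)$, and $B(z,r)$ is the open ball for this distance. Let $p_t$ be the heat kernel of $\R^2$. Let $p^D_t$, $e^{t\Delta}$ and $\Lambda>0$ be the Dirichlet heat kernel, semigroup and first eigenvalue of $D$. The \emph{harmonic radius} $R$ is defined by
$$
2\pi\int_0^\infty p^D_t(x,y)\,dt=\log\frac{R(x)}{|x-y|}+o(1)\qquad\text{as }y\to x .
$$
It is the conformal radius when $D$ is simply connected. Constants $C,c>0$ may change from line to line. Throughout, $0<\gamma<2$.

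Let $W$ be a white noise on $\R\times\R^2$. For $s\in[-\infty,\infty)$ and $t>s$ set
$$
X^s(t,x)=\sqrt{4\pi}\int_s^t\!\!\int_Dp^D_{t-t'}(x,y)\,W(dt',dy),\qquad X^s_\delta=e^{\delta^2\Delta}X^s .
$$
These fields are extended by zero elsewhere, and the superscript is dropped when $s=-\infty$. For $\delta,\delta'\ge0$,
\begin{equation}\label{cov}
\E[X^s_\delta(z)X^s_{\delta'}(z')]=2\pi\int_{|t-t'|}^{t+t'-2s}p^D_{w+\delta^2+\delta'^2}(x,x')\,dw\le\log^+\frac{\rho}{|z-z'|\vee\delta\vee\delta'}+C .
\end{equation}
The inequality holds if $t,t'\le s+5\rho^2$ and $\delta,\delta'\le\rho$. With $\rho=1$ it holds without restriction. There is a numerical constant $\kappa>0$ such that, locally uniformly in $D$,
\begin{equation}\label{var}
\sigma_r^2(x):=\Var X_r(t,x)=\log(\kappa R(x)/r)+o(1)\qquad\text{as }r\to0
\end{equation}
(see the appendix).

Let $M^s_\delta(dz)=\delta^{\gamma^2/2}e^{\gamma X^s_\delta(z)}dz$ on $(s,\infty)\times D$. Since $|z|^{-\gamma^2}$ is locally integrable, \eqref{cov} and dominated convergence show that $M^s_\delta(A)$ converges in $L^2$ for every bounded Borel set $A$. The limit $M^s$ is a Gaussian multiplicative chaos \cite{Ka}, and $M=M^{-\infty}$ is stationary in time. For $s<s'$ the field $X^s-X^{s'}$ is smooth on $\{t>s'\}$, and there $M^s=e^{\gamma(X^s-X^{s'})}M^{s'}$.

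\subsection{The notion of solution}

For a measure $\mu$ put
$$
G\mu(t,x)=\int_{\{t'<t\}}p^D_{t-t'}(x,y)\,\mu(dt',dy).
$$
The regularized version of \eqref{spde} is
\begin{equation}\label{reg}
\p_tU^\delta=\Delta U^\delta+\lambda\delta^{\gamma^2/2}e^{U^\delta}+\ve\,e^{\delta^2\Delta}\dot W .
\end{equation}
As in \cite{DPD,Ga,ORW}, we subtract the linear solution and pass to the limit in the remaining equation. Thus a \emph{solution} of \eqref{spde} on $[0,T]$ is a process $U=e^{t\Delta}u+\gamma X^0+v$, where $v$ is a bounded function on $[0,T]\times D$ satisfying
\begin{equation}\label{mild}
v=G(e^v\mu_\lambda),\qquad\mu_\lambda:=\lambda\exp(e^{t\Delta}u)\,M^0 .
\end{equation}
Replacing $X^0,M^0$ by $X^0_\delta,M^0_\delta$ gives exactly \eqref{reg}. The \emph{explosion time} $\tau_\lambda$ is the supremum of the times $T$ for which a solution exists. The \emph{blow-up set} $\Sigma_\lambda$ consists of those $x\in\overline D$ such that $v$ is unbounded in every neighborhood of $(\tau_\lambda,x)$.

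With $\chi(t)=e^{t\Delta}(u-\gamma X(0))$ we have
\begin{equation}\label{chi}
\mu_\lambda=\lambda e^\chi M\1_{\{t>0\}},\qquad\E\sup_{t\ge k}\|\chi(t)\|_\infty\le Ce^{-\Lambda k}\quad(k\ge1).
\end{equation}

\subsection{Main results}

In all the statements the initial datum $u$ is arbitrary and fixed. The first one identifies the critical noise intensity.

\begin{theorem}\label{thm1}
Let $\lambda>0$.
\begin{enumerate}
\item[i.] If $\gamma\le\gamma_c$, then almost surely $0<\tau_\lambda<\infty$. The solution is unique, $v$ is continuous, and $\|v(t)\|_\infty\to\infty$ as $t\nearrow\tau_\lambda$.
\item[ii.] If $\gamma_c<\gamma<2$, then almost surely there is no solution on any interval $[0,T]$ with $T>0$. The explosion time of \eqref{reg} tends to $0$ in probability as $\delta\to0$.
\end{enumerate}
\end{theorem}

In the remaining results $\gamma<\gamma_c$ is fixed, so that $Q^2>8$. We take $\theta$ from \eqref{theta} and set
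$$
\alpha=\gamma\theta,\qquad\beta=\alpha-Q=\sqrt{Q^2-8}.
$$
The next theorem takes the place of the Eyring--Kramers formula.

\begin{theorem}\label{thm2}
There is $c_\gamma\in(0,\infty)$, depending only on $\gamma$, such that the measure $\mm(dx)=c_\gamma R(x)^{\alpha^2/2}dx$ satisfies
$$
\lim_{\lambda\to0}\lambda^\theta\,\E\tau_\lambda=\frac1{\mm(D)} .
$$
\end{theorem}

We also obtain the joint law of the time and the place of the explosion.

\begin{theorem}\label{thm3}
As $\lambda\to0$, the diameter of $\Sigma_\lambda$ tends to $0$ in probability. For any measurable choice of $x_\lambda\in\Sigma_\lambda$, the law of $(\lambda^\theta\tau_\lambda,x_\lambda)$ converges weakly to the probability measure
$$
e^{-\mm(D)t}\,dt\;\mm(dx)\qquad\text{on }(0,\infty)\times D .
$$
\end{theorem}

In the unit disc, for instance, the limiting blow-up point has density proportional to $(1-|x|^2)^{\alpha^2/2}$.

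Besides an unpredictable transition, the pathwise notion of metastability \cite{CGOV} asks that the system look stationary beforehand. Here $U$ departs from the linear solution only for a bounded total time.

\begin{theorem}\label{thm4}
For every $\delta>0$, the Lebesgue measure of $\{t<\tau_\lambda:\|v(t)\|_\infty>\delta\}$ stays bounded in probability as $\lambda\to0$.
\end{theorem}

The constant $c_\gamma$ is expressed in Section \ref{nuc} through a random measure on the whole space, but we have no closed form for it. We do not determine the asymptotics of $\tau_\lambda$ at $\gamma=\gamma_c$.

\section{The deterministic equation weighted by a measure}\label{det}

For a measure $\mu$ on $\R\times\R^2$ define
$$
m_\mu(z,r)=r^{-2}\mu(B(z,r)),\qquad m^*(\mu)=\sup_{z,r}m_\mu(z,r),\qquad\|\mu\|=\sup_z\int\frac{|\mu|(dz')}{|z-z'|^2}.
$$
We have $|m_\mu|\le\|\mu\|$. Since $p_t(x)\le e^{-1}|z|^{-2}$, we also have $eG\mu\le\|\mu\|$.

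A finite positive measure on $\R\times D$ with bounded support is \emph{admissible} if
\begin{equation}\label{adm}
\lim_{k\to\infty}\sup_z\sum_{j\ge k}m_\mu(z,2^{-j})=0 .
\end{equation}
Such a measure has finite norm and charges no time slice. Cutting off the kernel near its singularity shows two further facts. First, for bounded $f$ the function $G(f\mu)$ is continuous on $\R\times\overline D$. Second, $\sup G(\mu\1_{J\times D})\to0$ as the length of the interval $J$ tends to $0$.

Picard iteration therefore gives a unique maximal solution $v_\mu\ge0$ of $v=G(e^v\mu)$. It is continuous up to a time $\tau(\mu)$, and its supremum norm diverges at $\tau(\mu)$ if this time is finite. Iterating from $0$ shows that $v_\mu$ lies below every \emph{supersolution}, meaning a bounded $V\ge0$ with $V\ge G(e^V\mu)$. Hence $v_\mu$ increases with $\mu$, and $\tau(\mu)=\infty$ exactly when a supersolution exists. By causality, $v_\mu$ and $\tau(\mu)$ are also defined for measures on $\{t>0\}$ which are admissible on bounded sets.

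\subsection{The explosion norm}

Write $\LL=\p_t-\Delta$. Let $\mu_0,\mu_1$ be admissible, let $0<\vartheta<1$, and put
$$
V=-\log\big((1-\vartheta)e^{-v_{\mu_0}}+\vartheta e^{-v_{\mu_1}}\big).
$$
This is a concave increasing function of $(v_{\mu_0},v_{\mu_1})$. So, as long as both solutions exist, Proposition \ref{super} gives
\begin{equation}\label{softmin}
\LL V\ge e^V\big((1-\vartheta)\mu_0+\vartheta\mu_1\big).
\end{equation}
The measures which do not produce an explosion thus form a convex set. We consider its gauge
$$
N(\mu)=N_D(\mu)=\inf\{a>0:\tau(\mu/a)=\infty\}.
$$
This definition, and (i)--(iii) below, also apply when $D=\R^2$.

\begin{prop}\label{norm}
For admissible measures the following hold.
\begin{enumerate}
\item[i.] $\sup G\mu\le N(\mu)\le e\sup G\mu\le\|\mu\|$.
\item[ii.] $N$ is monotone, positively homogeneous and subadditive. In particular, $|N(\mu)-N(\mu')|\le\|\mu-\mu'\|$.
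\item[iii.] If $N(\mu)<1$, then $v_\mu\le-\log(1-N(\mu))$. If $N(\mu)>1$ and $\mu$ is carried by $\{t\le T\}$, then $\tau(\mu)\le T$.
\item[iv.] Given $\eta>0$, there is $k$ such that $N(\sum\mu_i)\le(1+\eta)\max N(\mu_i)$ whenever the finitely many $\mu_i$ are carried by time intervals at mutual distance at least $k$.
\item[v.] If $0\in D$, then $N_{D/r}(\mu)\to N_{\R^2}(\mu)$ as $r\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
The constant $1$ is a supersolution when $eG\mu\le1$. Conversely, if $\tau(\mu)=\infty$, Proposition \ref{super} gives $\LL(1-e^{-v_\mu})\ge\mu$ and then $G\mu\le1$. This proves (i). Item (ii) follows from comparison and convexity.

For the first part of (iii), use \eqref{softmin} with $\mu_0=0$ and $\mu_1=\mu/\vartheta$, where $\vartheta>N(\mu)$. This produces a supersolution bounded by $-\log(1-\vartheta)$. For the second part, a solution which lives beyond $T$ is global.

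For (iv), normalize so that $\max N(\mu_i)=a:=(1+\eta)^{-1/2}$. Each $v_{\mu_i}$ vanishes before its interval, is bounded by $-\log(1-a)$, and decays exponentially after its interval. For large $k$, the sum $V=\sum v_{\mu_i}$ is therefore at most $v_{\mu_i}+\log(1/a)$ on the $i$-th interval. So $V$ is a supersolution for $a\sum\mu_i$, and $N(\sum\mu_i)\le1/a=(1+\eta)a$.

In (v), clearly $N_{D/r}\le N_{\R^2}$. Suppose that $N_{D/r}(\mu)\le a<1$ along a sequence $r\to0$. By (iii) the corresponding solutions $v_r$ are uniformly bounded. By \eqref{hk1}, the whole-plane potential of $e^{v_r}\mu$ is at most $v_r+Cr^2$ on the support of $\mu$. It is thus a supersolution in $\R^2$ for $e^{-Cr^2}\mu$, whence $N_{\R^2}(\mu)\le1$. Homogeneity finishes the proof.
\end{proof}

\subsection{Confinement of the blow-up set}

Fix an admissible $\mu$ with $\tau=\tau(\mu)<\infty$, and an open set $D'\subset D$. A closed dyadic interval $J\subset(-\infty,\tau)$ is called \emph{stable} if
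$$
\tau\big(\mu+2|J|^{2/3}\mu\1_{J\times D'}\big)>\max J .
$$
This small margin is enough to stop the hot region from travelling. The barrier in the proof is in the spirit of Agmon's decay estimates \cite{Ag}.

\begin{lemma}\label{confine}
Let $l_0$ be a power of $2$ smaller than a suitable numerical constant. Let $t_0\in l_0\mathbb Z$ satisfy $t_0<\tau\le t_0+3l_0$, and let $\{|x-x_*|\le l_0^{1/8}\}\subset D'$. Assume that all dyadic intervals $J\subset[t_0,\tau)$ with $|J|\le l_0$ are stable, and that for some $K$
$$
v_\mu(t_0,\cdot)\le K,\qquad e^{K+3}\big\|\mu\1_{\{t_0\le t<\tau,\ |x-x_*|\ge\sqrt{l_0}\}}\big\|\le1 .
$$
Then $v_\mu\le K+2$ on $\{t_0\le t<\tau,\ |x-x_*|\ge l_0^{1/8}\}$.
\end{lemma}

\begin{proof}
Take $x_*=0$ and write $v=v_\mu$. Cut $[t_0,\tau)$ into consecutive dyadic intervals $J_1,J_2,\dots$, choosing at each step the longest one of length at most $l_0$ which ends before $\tau$. Their lengths $l_k$ take each value at most twice, and $\tau-\min J_k\le3l_k$. Set
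$$
d_0=\sqrt{l_0},\qquad d_k=d_{k-1}+l_k^{1/7},\qquad d=l_0^{1/8}.
$$
For small $l_0$ we have $d_k\le d$ and $\sum_{k\ge1}l_k\le1$.

Let $\tau'$ be the first time after $t_0$ at which $v$ reaches $K+3$ in $\{|x|\ge d\}$, with $\tau'=\tau$ if there is none. Let $\nu_k$ be the restriction of $e^v\mu$ to
$$
\{t\in J_k,\ t<\tau'\}\cap\big(\{|x|<d_0\}\cup\{v>K+3\}\big),
$$
and put $w_k=G\nu_k$. Each $\nu_k$ is carried by $J_k\times D'$. The hypotheses give
\begin{equation}\label{split}
v\le K+1+\sum_kw_k\qquad\text{for }t_0\le t<\tau'.
\end{equation}
We prove by induction that
\begin{equation}\label{claim}
w_k\le l_k\qquad\text{on }\{t<\tau,\ |x|\ge d_k\}.
\end{equation}
With \eqref{split}, this yields $v\le K+2$ in $\{|x|\ge d\}$ until time $\tau'$. Continuity then forces $\tau'=\tau$, which proves the lemma.

Suppose that \eqref{claim} holds for all smaller indices. At $\nu_k$-almost every point with $|x|\ge d_{k-1}$ we have $v>K+3$, and hence $w_k>1$ by \eqref{split}. Therefore
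\begin{equation}\label{sub}
w_k\le G\big((\1_{\{|x|<d_{k-1}\}}+w_k)\nu_k\big).
\end{equation}

Let $\delta=l_k^{2/3}$. Since $J_k$ is stable, on $J_k$ we may form the function $V$ of \eqref{softmin} with $\vartheta=1/2$, $\mu_0=\mu$ and $\mu_1=\mu+2\delta\mu\1_{J_k\times D'}$. It satisfies $v\le V\le v+\log2$. So $f=V-v+\delta/(1+\delta)$ takes values in $[\delta/2,2]$, and
$$
\LL f\ge\big((1+\delta\1_{D'})e^{V-v}-1\big)e^v\mu\ge(1+\delta)f\nu_k .
$$
For a unit vector $\omega$ and $b=l_k^{-1/6}$ define
$$
g=\exp\Big(-b(\omega\cdot x-d_{k-1})+\frac{4b^2}{\delta}(t-\min J_k)\Big),\qquad\Gamma=4\delta^{-2}f^{1-\delta/4}g .
$$
The function $g^{4/\delta}$ solves the heat equation, and $\Gamma$ is a concave increasing function of $(f,g^{4/\delta})$. Moreover $\Gamma\ge2/\delta$ for $|x|<d_{k-1}$. Proposition \ref{super} thus gives
$$
\LL\Gamma\ge(1-\delta/4)(1+\delta)\Gamma\nu_k\ge(1+\delta/2)\Gamma\nu_k\ge(\1_{\{|x|<d_{k-1}\}}+\Gamma)\nu_k ,
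$$
and shows that $\Gamma$ dominates the potential of the last measure. Comparing with \eqref{sub}, we get $(w_k-\Gamma)^+\le G((w_k-\Gamma)^+\nu_k)$ on $J_k$. Advancing by short time steps, it follows that $w_k\le\Gamma\le8\delta^{-2}g$ on $J_k$.

After $J_k$ we have $\LL w_k=0\le\LL g$, so the bound $w_k\le8\delta^{-2}g$ persists. For $t<\tau$ and $|x|\ge d_k$, the choice $\omega=x/|x|$ gives
$$
w_k\le8e^{12}l_k^{-4/3}\exp(-l_k^{-1/42})\le l_k ,
$$
which is \eqref{claim}.
\end{proof}

\section{Multiscale estimates for the chaos}\label{chaos}

Let $n<8/\gamma^2$ be a positive integer, and put
$$
\psi(q)=\tfrac12\gamma^2q^2-\gamma Qq+4 .
$$
Given a ball $B=B(z,\rho)$ with $z=(t,x)$, we split the noise at time $s_B=t-3\rho^2$. Set
$$
H^s_B=X^s-X^{s\vee s_B},\qquad Z^s_B=\rho^{\gamma Q}\sup_Be^{\gamma H^s_B},\qquad\widetilde M^s_B=\rho^{-\gamma Q}M^{s\vee s_B}\1_B ,
$$
and $V^s_{B,j}=\sup_{z'}m_{\widetilde M^s_B}(z',2^{-j}\rho)$ for $j\ge0$. Then
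\begin{equation}\label{factor}
M^s\1_B\le Z^s_B\widetilde M^s_B,\qquad\text{and }H^s_B\text{ is independent of }\widetilde M^s_B .
\end{equation}
We also write $B^+=(t-\rho^2,t+2\rho^2)\times\{|x'-x|<\rho\}$.

\begin{lemma}\label{basic}
The following bounds hold uniformly in $B$ and $s$.
\begin{enumerate}
\item[i.] Let $g$ be a centered Gaussian variable with $\Var g\ge\sup_y\Var X^s_\rho(s_B,y)$. For $b>0$ and any convex nondecreasing $F\ge0$,
$$
\E F\big(\sup\nolimits_{B^+}e^{bH^s_B}\big)\le2\,\E F(Ce^{bg}).
$$
\item[ii.] If $B\subset\R\times D$, the oscillation $\osc_BH^s_B$ has a Gaussian tail.
\item[iii.] If $\rho\le2$ and $1\le q\le n$, then $\E(Z^s_B)^q+\E\,m_{M^s}(z,\rho)^q\le C\rho^{4-\psi(q)}$.
\item[iv.] If $1\le q\le n$, then $\E(V^s_{B,j})^q\le C2^{j\psi(q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B^+$, the field $H^s_B$ is obtained by running the heat flow from $X^s_\rho(s_B)$ for a time in $(\rho^2,4\rho^2)$. Using $p^D\le p$ and Jensen's inequality,
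$$
\sup_{B^+}e^{bH^s_B}\le C\int p_{8\rho^2}(x-y)\,e^{b|X^s_\rho(s_B,y)|}dy .
$$
A second application of Jensen's inequality gives (i).

By \eqref{hk3}, after rescaling $B$ to unit size, each derivative of $H^s_B$ of positive order has bounded variance. Sobolev embedding bounds the mean of the oscillation, and Fernique's theorem gives (ii).

Next we treat $j=0$ in (iv). By \eqref{cov},
$$
\E M^{s\vee s_B}(B)^n\le C\rho^{n\gamma^2/2}\int_{B^n}\prod_{i<k}a_{ik}\,dz_1\cdots dz_n,\qquad a_{ik}=\Big(\frac\rho{|z_i-z_k|}\Big)^{\gamma^2}.
$$
The product is at most $\frac1n\sum_i\prod_{k\ne i}a_{ik}^{n/2}$, and $n\gamma^2/2<4$. So the integral is at most $C\rho^{4n}$, and $\E(V^s_{B,0})^n\le C$. Together with \eqref{factor} and (i), where $\Var g=\log(1/\rho)+C$, this proves (iii).

For general $j$, put $r=2^{-j}\rho$. Each ball of radius $r$ meeting $B$ lies in one of $C16^j$ balls of radius $2r$. Apply the previous argument to $M^{s\vee s_B}$ on each of these, now with $\Var g=j\log2+C$. Each contributes at most $Cr^{\gamma Qq}2^{j\gamma^2q^2/2}$ to the $q$-th moment of $\rho^{\gamma Q}V^s_{B,j}$. Summing gives (iv).
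\end{proof}

A \emph{cell of level $k$} is a product of dyadic intervals of lengths $4^{-k},2^{-k},2^{-k}$. Let $B_k(z)$ be the ball of radius $\rho_k=2^{1-k}$ around the center of the level-$k$ cell containing $z$. It contains $B(z,2^{-k})$. At most $C16^k$ of these balls meet a given bounded set.

\emph{For the rest of this section, and in Sections \ref{nuc} and \ref{final}, we assume $\gamma<\gamma_c$.} Then $\theta$ is the larger root of $\psi$, and $\psi(Q/\gamma)<0$. The smaller root exceeds $2$, because $\psi(2)>0$ and $Q/\gamma>2$. The roots add up to $4/\gamma^2+1$, so we may take $n=\lfloor\theta\rfloor+1$. We fix $\bar q\in(\theta,n)$. Lemma \ref{basic}(iv) with $q=Q/\gamma$ gives
\begin{equation}\label{fine}
\E\|\widetilde M^s_B\|\le C\sum_{j\ge0}\E V^s_{B,j}\le C .
\end{equation}
In particular $M^0$ and $M$ are almost surely admissible on bounded sets.

\begin{lemma}\label{renewal}
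For each ball $B$, let $V_B\ge0$ be independent of $Z_B$, with $\|V_B\|_{L^{\bar q}}\le w$. Then for all $y>0$
$$
\sum_{k\ge0}16^k\sup_{B\text{ of radius }\rho_k}\PP(Z_BV_B>y)\le C(w/y)^\theta .
$$
\end{lemma}

\begin{proof}
Suppose first that $V_B=1$. Let $s_k=k\log2+C$, and let $Y_k$ be Gaussian with mean $-Qs_k$ and variance $s_k$. By Lemma \ref{basic}(i),
$$
\PP(Z_B>y)\le\E(2Z_B/y-1)^+\le2\,\E(Ce^{\gamma Y_k}/y-1)^+ .
$$
Since $\psi(\theta)=0$, the density of $Y_k$ at $\ell$ equals $e^{-4s_k}e^{-\alpha\ell}f_k(\ell)$, where $f_k$ is the Gaussian density with mean $\beta s_k$ and variance $s_k$. We have
\begin{equation}\label{sqrt}
|\ell-\beta s|/\sqrt s\ge\beta\big|\sqrt s-\sqrt{\ell^+/\beta}\big|
\end{equation}
and $s_k^{-1/2}\le C(\sqrt{s_{k+1}}-\sqrt{s_k})$. Hence $\sum_kf_k\le C$. The sum in the statement is therefore at most
$$
C\int e^{-\alpha\ell}(Ce^{\gamma\ell}/y-1)^+d\ell=C'y^{-\theta}.
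$$
In general, use
$$
\PP(Z_BV_B>y)\le\PP(Z_B>y/w)+\sum_{i\ge0}2^{-i\bar q}\,\PP(Z_B>2^{-i-1}y/w)
$$
and the fact that $\bar q>\theta$.
\end{proof}

The next lemma says that a large norm rarely arises from the accumulation of many scales.

\begin{lemma}\label{onescale}
For every bounded Borel set $E$ we have $\PP(\|M\1_E\|>y)\le Cy^{-\theta}$, and
$$
\lim_{\eta\to0}\ \sup_{y>0}\ y^\theta\,\PP\big(\|M\1_E\|>y,\ m^*(M\1_E)\le\eta y\big)=0 .
$$
\end{lemma}

\begin{proof}
On the event in question there is a point $z$ such that the numbers $m_k=m_{M\1_E}(z,2^{-k})$ satisfy $\sum_{k\ge0}m_k>cy$. Let $k_*$ be an index maximizing $m_k$, and let $j_0=\lfloor c/(6\eta)\rfloor$. For small $\eta$, the indices within distance $j_0$ of $k_*$ contribute at most $cy/2$. So some $k$ with $j=|k-k_*|>j_0$ has $m_k>c'y/j^2$, and the same bound holds for $m_{k_*}$. With $B=B_{k\wedge k_*}(z)$, \eqref{factor} gives
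$$
Z_B\min(V_{B,1},V_{B,j+1})>c'y/j^2 .
$$
By Lemma \ref{basic}(iv), this minimum is bounded in $L^n$ and exponentially small in $L^{Q/\gamma}$. By interpolation its $L^{\bar q}$ norm is at most $C2^{-cj}$. Lemma \ref{renewal} now bounds the probability by
$$
Cy^{-\theta}\sum_{j>j_0}(j^22^{-cj})^\theta,
$$
which proves the second assertion. The first follows, since Lemma \ref{renewal} with $V_B=V_{B,0}$ gives $\PP(m^*(M\1_E)>\eta y)\le C(\eta y)^{-\theta}$.
\end{proof}

\section{The critical noise intensity}\label{crit}

In this section we prove Theorem \ref{thm1}. We start with the endpoint, where the bound \eqref{fine} is no longer available.

\begin{prop}\label{endpoint}
If $\gamma=\gamma_c$, then $M^0$ is almost surely admissible on bounded sets.
\end{prop}

\begin{proof}
Now $Q^2=8$, $\theta=Q/\gamma=2+\sqrt2$ and $\psi(\theta)=0$. We take $n=11$, noting that $3\theta<11<8/\gamma^2$. We work in a bounded region and write $m_j(z)=\rho_j^{-2}M^0(B_j(z))$. We shall find $c_0\in(0,2)$ such that almost surely, for all large $k$ and all $z$,
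\begin{enumerate}
\item[(a)] $m_k(z)\le k^{-c_0}$;
\item[(b)] if $m_k(z)>k^{-2}$, then fewer than $\log^4k$ indices $j\in[k/2,k]$ have $m_j(z)>k^{-2}$.
\end{enumerate}
This suffices. Indeed, applying (b) to the last index $k\in[K,2K]$ with $m_k(z)>K^{-2}$, we get
$$
\sum_{K\le j\le2K}m_j(z)\le K^{-c_0}\log^4(2K)+2/K ,
$$
and summing over dyadic $K$ gives \eqref{adm}.

Both (a) and (b) depend only on the level-$k$ cell of $z$, so we take $z$ to be its center. Lemma \ref{basic}(iii) with $q=\theta$ and the Borel--Cantelli lemma allow two reductions.
\begin{itemize}
\item Almost surely $Z^0_B\le j$ for all but finitely many of the balls $B=B_j(\cdot)$. So we may assume that $Z^0_{B_j(z)}\le k$ for all $j\le k$.
\item At most $Ck^{-10}16^k$ cells lie within distance $k^{-10}$ of the boundary of $(0,\infty)\times D$. Each has $m_k>k^{-2}$ with probability at most $Ck^{2\theta}16^{-k}$, and $2\theta<9$. So we may assume that $z$ lies in $(0,\infty)\times D$, at distance at least $k^{-10}$ from the boundary.
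\end{itemize}

The variables $H_j=H^0_{B_j(z)}(z)$, $j\le k$, have independent Gaussian increments, because $t-s_{B_j(z)}\in[\frac{11}4\rho_j^2,\frac{13}4\rho_j^2]$ decreases with $j$. Let $\varsigma_j=\Var H_j$. By \eqref{cov} and \eqref{hk1},
$$
j\log2-C\log k\le\varsigma_j\le j\log2+C .
$$
The increments $\varsigma_j-\varsigma_{j-1}$ are bounded above, and they are bounded away from $0$ for $j\ge k/2$.

Let $\widetilde\PP$ have density $e^{QH_k-Q^2\varsigma_k/2}$ with respect to $\PP$. Under $\widetilde\PP$ there is a Brownian motion $\mathsf b$ such that
$$
Y_j:=H_j+Q\log\rho_j=\mathsf b(\varsigma_j)+O(\log k),
$$
with a deterministic error. For $k/2\le j\le k$ and $B=B_j(z)$, put
$$
\Omega_j=m_j(z)e^{-\gamma Y_j}\le e^{\gamma\osc_BH^0_B}\,V^0_{B,0}.
$$
The tilt is a deterministic shift of the noise, so the two factors on the right remain independent. It shifts $H^0_B$ by $Q\Cov(H^0_B(\cdot),H_j)$, which has bounded oscillation on $B$ by \eqref{hk2}. It shifts $X^{s_B}(z')$ by at most $Q\log^+(\rho_j/|z-z'|)+C$, and not at all if $j=k$. Since $\gamma Q<4$, we conclude that
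$$
\widetilde\E\,\Omega_j\le C\qquad\text{and}\qquad\widetilde\E\,\Omega_k^{11}\le C .
$$
Now $e^{-QY_k}=(\Omega_k/m_k)^\theta$. So for any event $\A\subset\{m_k(z)>a\}$, H\"older's inequality gives
\begin{equation}\label{tilt}
16^k\,\PP(\A)\le C\,\widetilde\E[e^{-QY_k};\A]\le Ca^{-\theta}\,\widetilde\PP(\A)^\varkappa,\qquad\varkappa=1-\frac\theta{11}>\frac23 .
\end{equation}

Outside an event of $\widetilde\PP$-probability $Ck^{-19}$, all the $\Omega_j$ are at most $k^{20}$, and $\mathsf b$ oscillates by at most $\log k$ between consecutive points of $0,\varsigma_0,\dots,\varsigma_k$. Take $L=C\log k$ with $C$ large. The first reduction then forces $\mathsf b\le L$ on $[0,\varsigma_k]$. For $j\ge k/2$, the inequality $m_j>k^{-2}$ forces $\mathsf b\ge-L$ on $[\varsigma_{j-1},\varsigma_j]$.

If (a) fails, $\mathsf b$ stays below $L$ and ends above $-L$. By the reflection principle this has probability at most $CL^3k^{-3/2}$.

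If (b) fails, $\mathsf b$ spends a time $c\log^4k$ in $[-L,L]$ before exceeding $L$. From any starting point the mean of this occupation time is at most $CL^2$. By the Markov property the probability is at most $Ce^{-c\log^2k}$.

In the two cases, the right side of \eqref{tilt} is at most $Ck^{c_0\theta}(L^3k^{-3/2})^\varkappa$ and $Ck^{2\theta-19\varkappa}$ respectively. Both are summable in $k$ if $c_0$ is small. The Borel--Cantelli lemma gives (a) and (b).
\end{proof}

Above the threshold we use the size-biasing argument which is classical for multiplicative chaos.

\begin{prop}\label{above}
Let $\gamma_c<\gamma<2$. Let $B_\circ=B(z_0,r_0)$, where $r_0\le1/2$ and $B(z_0,4r_0)$ is relatively compact in $\R\times D$. Then
$$
\bar m:=\sup\{m_M(z,r):z\in B_\circ,\ r\le r_0\}=\infty\qquad\text{almost surely.}
$$
\end{prop}

\begin{proof}
Choose $a\in(Q,\sqrt8)$ and $q\in(0,1)$ with $a^2(1+q)<8$. Consider the measure
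$$
\Xi_r(dz)=|B_\circ|^{-1}\1_{B_\circ}(z)\,e^{aX_r(z)-a^2\sigma_r^2(x)/2}dz,
$$
and write $\bar\Xi_r$ for its total mass. Under $\bar\Xi_r\PP$, the field has the law of $X+a\Cov(X(\cdot),X_r(\zeta))$, with $\zeta$ uniform in $B_\circ$ and independent of $X$.

Let $B$ be a ball of radius $\rho\in[r,1]$. The conditional mean of $\Xi_r(B)$ given $H_B$ is at most $C\rho^{4+a^2/2}\sup_{B^+}e^{aH_B}$. By Jensen's inequality and Lemma \ref{basic}(i),
$$
\E\,\Xi_r(B)^q\le C\rho^{q(4+a^2/2-a^2q/2)}.
$$
Decomposing into dyadic annuli around $\zeta$, we obtain
\begin{equation}\label{ui}
\E\,\bar\Xi_r^{1+q}\le C\sup_{\zeta\in B_\circ}\ \sum_{k:\ r\le2^{-k}\le1}2^{ka^2q}\,\E\,\Xi_r(B(\zeta,2^{-k}))^q\le C .
\end{equation}

Now take $B=B(\zeta,r)$. On $B$ the shift is at least $a\log(1/r)-C$, by \eqref{hk1}. So the value of $\bar m$ for the shifted field is at least
$$
c\,r^{-\gamma(a-Q)}\,e^{\gamma\inf_BH_B}\,V_{B,0}.
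$$
Here $\inf_BH_B/\log(1/r)\to0$ in probability, by Lemma \ref{basic}(ii). The variable $V_{B,0}$ has mean at least $c$, by \eqref{hk1}, and bounded second moment. It therefore exceeds a positive constant with probability bounded away from $0$.

Hence the event $\{\bar m>r^{-\gamma(a-Q)/2}\}$ has $\bar\Xi_r\PP$-probability bounded away from $0$ as $r\to0$. By \eqref{ui} and H\"older's inequality, the same is true under $\PP$. Thus $\PP(\bar m=\infty)>0$.

Shifting the noise by a smooth compactly supported function multiplies $M$ by a factor bounded above and below. So the event $\{\bar m=\infty\}$ is invariant under such shifts, and it has probability one by Proposition \ref{gauss}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\gamma\le\gamma_c$. By \eqref{fine} and Proposition \ref{endpoint}, Section \ref{det} applies to $\mu_\lambda$, and only the finiteness of $\tau_\lambda$ remains to be shown. By Proposition \ref{norm}(i) and a Cameron--Martin shift, the event $N(M\1_{[i,i+1)\times D})>2/\lambda$ has positive probability. By ergodicity it occurs for infinitely many $i\ge0$. Since $\chi(t)\to0$ uniformly, \eqref{chi} and Proposition \ref{norm}(iii) give $\tau_\lambda<\infty$.

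Let $\gamma>\gamma_c$ and $T>0$. Choose $B(z_0,4r_0)$ relatively compact in $(0,T)\times D$. For $z\in B_\circ$, $r\le r_0$ and any $\mu\ge0$,
$$
G\mu(t+2r^2,x)\ge c\,m_\mu(z,r).
$$
By Proposition \ref{above}, $G\mu_\lambda$ is unbounded before time $T$. So \eqref{mild} has no bounded solution on $[0,T]$.

Finally, let $\mu^\delta=\lambda\exp(e^{t\Delta}u)M^0_\delta$. If the solution of \eqref{reg} lives beyond $T$, Proposition \ref{norm} gives $m_{\mu^\delta}(z,r)\le1/c$ for all such $(z,r)$. On the other hand, we can choose finitely many deterministic pairs $(z,r)$ so that, with probability close to one, $m_{\mu_\lambda}(z,r)>2/c$ for one of them. Since $m_{\mu^\delta}(z,r)\to m_{\mu_\lambda}(z,r)$ in probability, the probability of living beyond $T$ tends to $0$.
\end{proof}

\section{The probability of a nucleation}\label{nuc}

We return to $\gamma<\gamma_c$. Let $E_i=[i,i+1)\times D$, $M_i=M\1_{E_i}$ and $b=1/(2\gamma\beta)$. A \emph{nucleus of $E_i$ at level $y$} is a ball $B\subset E_i$ of radius $y^{-b}$ such that
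$$
\|M\1_{(E_i\cup E_{i+1})\setminus B}\|\le y .
$$

\begin{theorem}\label{tail}
There is $c_\gamma\in(0,\infty)$, depending only on $\gamma$, for which the following hold as $y\to\infty$.
\begin{enumerate}
\item[i.] If $\U=D$ or $\U$ is a square in $D$, then $y^\theta\,\PP\big(N(M\1_{[0,1)\times\U})>y\big)\to\mm(\U)$.
\item[ii.] $y^\theta\,\PP\big(\|M_0\|>y\text{ and }E_0\text{ has no nucleus at level }y\big)\to0$.
\end{enumerate}
\end{theorem}

We first describe $M$ near a point where the field is high. In the next two lemmas we fix a point of $\R\times D$ and take it as the origin. Constants may depend on this point. Put
$$
r_0=\min\{1,\tfrac12\dist(0,\p D)\},\qquad g_r=X_r(0),\qquad\sigma_r=\sigma_r(0).
$$
Define $T_r\mu(A)=r^{-2}\mu(\{(r^2t,rx):(t,x)\in A\})$. This map preserves $\|\cdot\|$ and $m^*$, and $N_{D/r}(T_r\mu)=N_D(\mu)$.

\begin{lemma}\label{zoom}
Let $E$ be a bounded neighborhood of the origin. Let $\mu_{r,a}$ have the law of $r^{-\gamma Q}e^{-\gamma g_r}T_r(M\1_E)$ conditioned on $g_r=a\sigma_r^2$. There is a random measure $\M$, whose law depends only on $\gamma$, and a coupling in which
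$$
\|\mu_{r,a}-\M\|\to0\quad\text{in probability as }r\to0,\ a\to\alpha .
$$
Almost surely $\M$ is admissible on bounded sets and $\|\M\1_{\{|z|\ge A\}}\|\to0$ as $A\to\infty$. With positive probability $\M(B(0,1))>0$.
\end{lemma}

\begin{proof}
Let $C_r(z)=\Cov(X(z),g_r)$. The conditioned field has the law of $X+a'C_r$, where $a'=a-g_r/\sigma_r^2$ tends to $\alpha$ in probability. So we may take, on the dilate of $E$,
\begin{equation}\label{repr}
\mu_{r,a}=e^{\gamma a'\varphi_r}\widehat M_r,\qquad\widehat M_r=r^{-\gamma Q}e^{-\gamma g_r}T_rM,\qquad\varphi_r(t,x)=C_r(r^2t,rx)-\sigma_r^2 .
\end{equation}
By \eqref{cov}, \eqref{var} and \eqref{hk1}, for $r\le r_0$ we have $\varphi_r\le C-\log^+|z|$ on that set, and $|\varphi_r|\le C$ on $B(0,1)$.

\emph{Bounded sets.} By scaling, $(\widehat M_r,g_r)$ has the law of the pair $(e^{-\gamma g_1}M,g_1)$ built in the domain $D/r$. We build all these pairs from the same white noise. Define also
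$$
\widehat X(t,x)=\sqrt{4\pi}\iint\big[p_{t-t'}(x-y)\1_{\{t'<t\}}-p_{1-t'}(y)\1_{\{t'<0\}}\big]W(dt',dy),
$$
and let $\widehat M$ be its chaos, regularized with the whole-plane semigroup.

With $X$ the field of $D/r$, the difference $h_r=X-g_1-\widehat X$ is a smooth solution of the heat equation in $\R\times D/r$. There we have $\widehat M_r=e^{\gamma h_r}\widehat M$. Let $|z|\le A$ and let $T$ be large. The noise after time $-T$ contributes at most $CTr^2$ to $\Var h_r(z)$, by \eqref{hk1}. The earlier noise contributes at most $C_A/T$, by \eqref{hk3}. Hence $\Var h_r\to0$ locally uniformly, and interior estimates give $h_r\to0$ locally uniformly in probability.

Similarly,
$$
\varphi_r(z)=2\pi\int_0^\infty\big(p^{D/r}_{w+1+|t|}(x,0)-p^{D/r}_{w+2}(0,0)\big)dw
$$
converges locally uniformly to the corresponding whole-plane integral $\varphi(z)$, because \eqref{hk2} bounds the integrand by $C_A(1+w)^{-3/2}$. Set
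$$
\M=e^{\gamma\alpha\varphi}\widehat M .
$$
This measure is admissible on bounded sets and has positive mean density. On each bounded set, the density of $\mu_{r,a}$ with respect to $\M$ tends uniformly to $1$ in probability.

\emph{Far regions.} For $2^jr\le r_0$, let $B^j=B(0,2^jr)$ in the original coordinates, and put $\xi_j=\sup_{B^j}H_{B^j}-g_r$. The centered Gaussian variable $H_{B^j}(0)-g_r$ has variance at most $C(1+j)$, and Lemma \ref{basic}(ii) controls the rest of $\xi_j$. On the event $\{|a'-\alpha|\le\beta/4\}$, \eqref{factor} and \eqref{repr} give
$$
\|\mu_{r,a}\1_{\{2^{j-1}\le|z|<2^j\}}\|\le C\,2^{-3j\gamma\beta/4}\,e^{\gamma\xi_j}\,\|\widetilde M_{B^j}\| .
$$
By the above and \eqref{fine}, each of the last two factors exceeds $2^{j\gamma\beta/4}$ with probability at most $Ce^{-cj}$. So, apart from an event of probability $Ce^{-cJ}+o(1)$, the annuli with $j\ge J$ have total norm at most $C2^{-J\gamma\beta/4}$.

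The part of $\mu_{r,a}$ in $\{|z|\ge r_0/(2r)\}$ has norm at most $Cr^{3\gamma\beta/4}e^{-\gamma g_r}\|M\1_E\|$, which tends to $0$ in probability.

The bound on the annuli passes to $\M$, by the convergence on bounded sets followed by monotone convergence. All the claims follow.
\end{proof}

Put $N(\M)=\lim_{A\to\infty}N_{\R^2}(\M\1_{B(0,A)})$. Items (ii) and (v) of Proposition \ref{norm} show that
\begin{equation}\label{Nconv}
N_{D/r}(\mu_{r,a})\to N(\M)\qquad\text{in probability.}
\end{equation}

Next we integrate over scales. Write $L=\gamma^{-1}\log y$ and $s=\log(1/r)$. For $\ell\in\R$, let $\E_{r,\ell}$ be the expectation conditioned on $g_r=L+\ell+Qs$. Under this conditioning,
\begin{equation}\label{cond}
y^{-1}T_r(M\1_E)\ \text{ has the law of }\ e^{\gamma\ell}\mu_{r,a},\qquad a=(L+\ell+Qs)/\sigma_r^2 .
\end{equation}
Notice that $a\to\alpha$ when $y\to\infty$ and $s/L\to1/\beta$.

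\begin{lemma}\label{scales}
Let $\eta>0$ and $0\le\Phi_{y,r}\le C\1_{\{m_M(0,r)>\eta y\}}$. Suppose that, for almost every $\ell$, $\E_{r,\ell}\Phi_{y,r}\to\phi(\ell)$ whenever $y\to\infty$ and $s/L\to1/\beta$. Then
$$
\lim_{y\to\infty}y^\theta\int_0^1\E\Phi_{y,r}\,\frac{dr}{r^5}=\frac{(\kappa R(0))^{\alpha^2/2}}\beta\int_\R e^{-\alpha\ell}\phi(\ell)\,d\ell .
$$
\end{lemma}

\begin{proof}
The range $r\ge r_0$ contributes $O(y^{\theta-n})$, so we discard it. Write $\sigma_r^2=s+k(s)$. By \eqref{var}, $k(s)$ is bounded and tends to $\log(\kappa R(0))$. Condition on $g_r$, complete the square and use $\alpha^2/2-\alpha Q+4=0$. The quantity under study becomes
\begin{equation}\label{square}
\iint e^{-\alpha\ell}\,e^{\alpha^2k(s)/2}\,\frac{e^{-\Theta^2/2}}{\sqrt{2\pi}\,\sigma_r}\ \E_{r,\ell}\Phi_{y,r}\ ds\,d\ell,\qquad\Theta=\frac{L+\ell-\beta s-\alpha k(s)}{\sigma_r}.
\end{equation}
For fixed $\ell$, the measure $(2\pi\sigma_r^2)^{-1/2}e^{-\Theta^2/2}ds$ has total mass tending to $1/\beta$. All but $o(1)$ of this mass lies in $\{|s-L/\beta|\le L^{2/3}\}$. This identifies the limit of the integral in $s$, and it remains to dominate in $\ell$.

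By \eqref{repr},
$$
\mu_{r,a}(B(0,1))\le e^{C|a'|}e^{\gamma\xi_0}V_{B^0,0}.
$$
Since $\bar q<n$, H\"older's inequality bounds the $\bar q$-th moment of the right side by $Ce^{C|a|}$. Also $|a|\le\alpha+C|\Theta|$. So \eqref{cond} and Markov's inequality bound the integrand of \eqref{square} by
$$
Ce^{-\alpha\ell}\min(1,e^{\gamma\bar q\ell})\,\sigma_r^{-1}e^{-\Theta^2/4}.
$$
By \eqref{sqrt}, the integral of this in $s$ is at most $Ce^{-\alpha\ell}\min(1,e^{\gamma\bar q\ell})$. That function is integrable because $\gamma\bar q>\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
For $\eta>0$ define the sojourn
$$
I_\eta(\mu)=\int_{\R^3}\int_0^\infty\1_{\{m_\mu(z,r)>\eta\}}\,\frac{dr}{r^5}\,dz .
$$
It is invariant under translations and under $T_r$. It is finite for admissible measures and for their limits in norm, such as $\M$, since the integrand then vanishes outside a compact subset of $\R^3\times(0,\infty)$.

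If $m_\mu(z_1,r_1)>9\eta$, then $m_\mu(z,r)>\eta$ whenever $|z-z_1|<r_1$ and $2r_1<r<3r_1$. Therefore
$$
\Psi(\mu)=\1_{\{m^*(\mu)>9\eta\}}/I_\eta(\mu)
$$
is bounded by a numerical constant.

Let $E=[0,1)\times\U$ and $\mu=M\1_E/y$. For any event $\A$, Fubini's theorem gives
\begin{equation}\label{berman}
y^\theta\,\PP(\A,\ m^*(\mu)>9\eta)=\int dz\ y^\theta\!\int_0^\infty\E\big[\1_\A\1_{\{m_\mu(z,r)>\eta\}}\Psi(\mu)\big]\frac{dr}{r^5}.
\end{equation}
By Markov's inequality, radii above any fixed positive number contribute $O(y^{\theta-n})$. For $r\le1$ the point $z$ ranges over a bounded set, and by Lemma \ref{renewal} the inner expression is bounded uniformly in $z$ and $y$. We may therefore take the limit separately for each $z$. It vanishes for $z\notin\overline E$, so let $z$ be interior to $E$.

For (i), take $\A=\{N(\mu)>1\}$. If $\|\nu-\nu'\|\le\delta<\eta$, then $I_{\eta+\delta}(\nu')\le I_\eta(\nu)\le I_{\eta-\delta}(\nu')$. For almost every $\ell$, the following holds almost surely. The monotone function $\eta'\mapsto I_{\eta'}(\M)$ is continuous at $\eta e^{-\gamma\ell}$, and none of the inequalities in the next display is an equality. By \eqref{cond}, Lemma \ref{zoom} and \eqref{Nconv}, Lemma \ref{scales} thus applies with
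$$
\phi_\eta(\ell)=\E\Big[\frac1{I_\eta(e^{\gamma\ell}\M)};\ e^{\gamma\ell}N(\M)>1,\ e^{\gamma\ell}\M(B(0,1))>\eta,\ e^{\gamma\ell}m^*(\M)>9\eta\Big].
$$
Hence \eqref{berman} converges to $c(\eta)\int_\U R^{\alpha^2/2}$, where
$$
c(\eta)=\frac{\kappa^{\alpha^2/2}}{\beta}\int_\R e^{-\alpha\ell}\phi_\eta(\ell)\,d\ell .
$$
This number depends only on $\gamma$ and $\eta$. It is positive because $\phi_\eta(\ell)>0$ for large $\ell$. The left side of \eqref{berman} shows that $c(\eta)$ is nondecreasing as $\eta\searrow0$, and it stays bounded by Lemma \ref{onescale}. We set
$$
c_\gamma=\lim_{\eta\to0}c(\eta).
$$
Since $N\le\|\cdot\|$, the second part of Lemma \ref{onescale} now gives (i).

For (ii), take $\U=D$ and let $\A$ be the event in the statement. For large $y$ we have $B(z,y^{-b})\subset E_0$, so $\A$ implies
$$
\|M\1_{(E_0\cup E_1)\setminus B(z,y^{-b})}\|>y .
$$
When $s/L\to1/\beta$ we have $r=y^{-2b+o(1)}$, and so $y^{-b}/r\to\infty$. By Lemma \ref{zoom}, applied to $E_0\cup E_1$, the conditional probability of $\A$ tends to $0$. Lemma \ref{scales} with $\phi=0$ shows that \eqref{berman} tends to $0$ for each $\eta$. Lemma \ref{onescale} then gives (ii).
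\end{proof}

\section{Asymptotic behavior of $\tau_\lambda$ and $\Sigma_\lambda$ for small $\lambda$}\label{final}

Set $y=1/\lambda$ and $k_y=\lceil\log^2y\rceil$. For fixed $\eta\in(0,1]$, call the block $E_i$ \emph{active} if $\|M_i\|>\eta y$.

Active blocks do not cluster. By Theorem \ref{tail}(ii), $E_0$ and $E_1$ are both active with probability $o(y^{-\theta})$. For $i\ge2$, Lemma \ref{onescale} and Proposition \ref{gauss}(ii) bound the corresponding probability for $E_0$ and $E_i$ by $Cy^{-2\theta/(1+e^{-\Lambda})}$. Therefore
\begin{equation}\label{nocluster}
\sum_{i=1}^{k_y}\PP(E_0\text{ and }E_i\text{ are active})=o(y^{-\theta}).
\end{equation}

Let $A_i^\U=\{N(M\1_{[i,i+1)\times\U})>y\}$, and let $i_*$ be the first $i\ge0$ for which $A_i^D$ occurs.

\begin{lemma}\label{first}
For $\U$ as in Theorem \ref{tail} and $T>0$,
$$
\lim_{y\to\infty}\PP\big(i_*\le Ty^\theta,\ A^\U_{i_*}\big)=\mm(\U)\int_0^Te^{-\mm(D)t}dt .
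$$
\end{lemma}

\begin{proof}
Let $\pi_\U=\PP(A_0^\U)$. Uniformly in $k$, and up to errors $o(y^{-\theta})$,
$$
\PP(i_*\ge k,\ A^\U_k)\approx\PP(i_*\ge k-k_y,\ A_k^\U)\approx\pi_\U\,\PP(i_*\ge k-k_y)\approx\pi_\U\,\PP(i_*\ge k).
$$
The first error is bounded by \eqref{nocluster}. The second is at most $e^{-\Lambda k_y}$, by Proposition \ref{gauss}(ii). The third is at most $k_y\pi_D^2$.

For $\U=D$ this is a recursion, which gives $\PP(i_*\ge k)=(1-\pi_D)^k+o(1)$ uniformly in $k$. It remains to sum over $k\le Ty^\theta$ and to use Theorem \ref{tail}(i).
\end{proof}

The noise itself provides the margin needed in Lemma \ref{confine}.

\begin{lemma}\label{stable}
Let $D'$ be open and relatively compact in $D$, and let $q>6$ and $l_0\le1\le T$. The probability that some dyadic interval $J\subset[1,T]\cap[0,\tau_\lambda)$ with $|J|\le l_0$ is not stable for $\mu_\lambda$ is at most $Cl_0^{1/6}(T/l_0)^{1/q}$. The constant does not depend on $\lambda$, $l_0$ or $T$.
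\end{lemma}

\begin{proof}
Let $J=[a,a+l]$. Choose a smooth $f\ge0$, compactly supported in $(a-l,a+2l)\times D$, such that $\gamma f=2l^{2/3}$ on $J\times D'$ and $\|\LL f\|_{L^2}\le Cl^{1/6}$. Shifting the noise by $\LL f/\sqrt{4\pi}$ turns $\mu_\lambda$ into $e^{\gamma f}\mu_\lambda$. The Cameron--Martin density $\mathcal D$ of this shift satisfies $\|\mathcal D-1\|_{L^q}\le Cl^{1/6}$.

Let $\tau^f=\tau(e^{\gamma f}\mu_\lambda)\le\tau_\lambda$. If $J$ ends before $\tau_\lambda$ and is not stable, then $\tau^f\le a+l<\tau_\lambda$. The events $\{\tau^f\le a-l\}$ and $\{\tau_\lambda\le a-l\}$ coincide. Hence
\begin{align*}
\PP(\tau^f\le a+l<\tau_\lambda)&=\E\big[(\mathcal D-1)\1_{\{a-l<\tau_\lambda\le a+l\}}\big]\\
&\le Cl^{1/6}\,\PP(a-l<\tau_\lambda\le a+l)^{1-1/q}.
\end{align*}
For fixed $l$ there are at most $T/l$ intervals, and the probabilities on the right add up to at most $2$. By H\"older's inequality these intervals contribute at most $Cl^{1/6}(T/l)^{1/q}$. Summing over dyadic $l\le l_0$ gives the result.
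\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix a large $T$, then a small $\eta'>0$, and put $K=\log(2/\eta')$. Finally, take $\eta$ much smaller than $\eta'$. Let $\mathcal G$ be the event on which all of the following hold.
\begin{itemize}
\item $i_*\le Ty^\theta$.
\item The active blocks with index in $[0,Ty^\theta]$ have indices at least $k_y$, and any two of these indices differ by more than $k_y$.
\item Each of these blocks has a nucleus at level $\eta y$ and satisfies $|N(M_i)/y-1|>\eta'$.
\item $|\chi|\le\eta$ for $t\ge k_y$, and $\|\mu_\lambda\1_{E_i}\|\le2\eta$ for $0\le i<k_y$.
\end{itemize}
By Lemma \ref{first}, \eqref{nocluster}, Theorem \ref{tail}, Lemma \ref{onescale} and \eqref{chi},
\begin{equation}\label{good}
\limsup_{\lambda\to0}\PP(\mathcal G^c)\le e^{-\mm(D)T}+CT\eta',
\end{equation}
which can be made arbitrarily small.

\emph{The time of explosion.} On $\mathcal G$, let $B_*=B((t_*,x_*),\varrho)$ be a nucleus of $E_{i_*}$, where $\varrho=(\eta y)^{-b}$. Let $\mu_-$ be the restriction of $\mu_\lambda$ to $\{t<i_*+1\}\setminus B_*$. We split $\mu_-$ into two parts.

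The first part is carried by the active blocks before $E_{i_*}$. By Proposition \ref{norm}(iv), for large $y$ its $N$-norm is at most $e^\eta(1+\eta)(1-\eta')$. The second part has $\|\cdot\|$-norm at most $2\eta$ in every block. By the exponential decay of $p^D$, its potential is at most $C\eta$.

By subadditivity, $N(\mu_-)\le1-\eta'/2$. Thus $v=v_{\mu_-}\le K$ up to time $t_*-\varrho^2$. On the other hand,
$$
N(\mu_\lambda\1_{B_*})\ge e^{-\eta}(1+\eta'-\eta)>1 .
$$
We conclude that
\begin{equation}\label{window}
i_*\le t_*-\varrho^2<\tau_\lambda\le t_*+\varrho^2\le i_*+1\qquad\text{on }\mathcal G .
\end{equation}

\emph{The place of explosion.} Let $\U\subset D$ be a closed square, and let $D'$ be an open neighborhood of $\U$ which is relatively compact in $D$. On $\mathcal G\cap A^\U_{i_*}$ the nucleus meets $\R\times\U$, so $\dist(x_*,\U)\le\varrho$.

Let $l_0$ be the power of $2$ in $[\varrho^2,2\varrho^2)$, and let $t_0$ be the largest multiple of $l_0$ not exceeding $t_*-\varrho^2$. Apply Lemma \ref{stable} with horizon $Ty^\theta+1$ and $q$ large. Since $l_0$ is of order $y^{-2b}$, the stability hypothesis of Lemma \ref{confine} fails with probability $o(1)$. Its other hypotheses hold by \eqref{window}, provided that $2\eta e^{K+3}\le1$.

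So, on $\mathcal G\cap A^\U_{i_*}$ and outside an event of vanishing probability, $\Sigma_\lambda$ lies in the disc of radius $l_0^{1/8}$ around $x_*$. Together with Lemma \ref{first}, \eqref{good} and \eqref{window}, this gives, for every bounded open interval $I\subset(0,\infty)$,
$$
\liminf_{\lambda\to0}\PP\big(\lambda^\theta\tau_\lambda\in I,\ \Sigma_\lambda\subset D',\ \operatorname{diam}\Sigma_\lambda\le\lambda^{b/5}\big)\ge\mm(\U)\int_Ie^{-\mm(D)t}dt .
$$
Every open subset of $(0,\infty)\times D$ is approximated from inside, in measure, by finite unions of disjoint closed boxes. The convergence in law follows from the portmanteau theorem. Applying the same approximation to the whole of $(0,\infty)\times D$ gives the claim on the diameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{thm3}, it is enough to show that $\lambda^\theta\tau_\lambda$ is uniformly integrable for small $\lambda$. Let
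$$
F(k)=\PP\big(N(M_i)\le2y\text{ for all }0\le i<k\big).
$$
By Lemma \ref{first} at level $2y$, there is a fixed $T$ such that $k_0=\lceil Ty^\theta\rceil$ satisfies $F(k_0)\le1/2$ for large $y$. Proposition \ref{gauss}(ii) gives $F(3k)\le F(k)^{3/2}$ as soon as $e^{-\Lambda k}\le1/3$.

Suppose that $|\chi|\le\log2$ after time $k$, and that $N(M_i)>2y$ for some $k\le i<2k$. Then $\tau_\lambda\le2k$. So stationarity and \eqref{chi} give
$$
\PP(\tau_\lambda>2\cdot3^jk_0)\le Ce^{-\Lambda3^j}+2^{-(3/2)^j}\qquad(j\ge0).
$$
All moments of $\lambda^\theta\tau_\lambda$ are therefore bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
On $\mathcal G$ and for $t<i_*$, the splitting of $\mu_-$ above gives
$$
\|v(t)\|_\infty\le e^K\|G\mu_-(t)\|_\infty\le Ce^K\Big(\eta+\sum_{0\le i\le t,\ E_i\text{ active}}e^{-\Lambda(t-i)}\Big).
$$
Choose $\eta$ so that $Ce^K\eta\le\delta/2$. Integrating in $t$ and using \eqref{window}, the set in the statement has measure at most $1+Ce^K\mathcal N/\delta$. Here $\mathcal N$ is the number of active blocks with index in $[0,Ty^\theta]$. By Lemma \ref{onescale}, $\E\mathcal N\le CT\eta^{-\theta}$ for all small $\lambda$. With \eqref{good}, this proves the theorem.
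\end{proof}

\section{Appendix}

\subsection{Heat kernel estimates}

For $x\in D$ and $y\in\R^2$ we have
\begin{equation}\label{hk1}
0\le p_w(x-y)-p^D_w(x,y)\le C\dist(x,\p D)^{-2}
\end{equation}
by the maximum principle. Also $p^D_w\le Ce^{-\Lambda w}$ for $w\ge1$. Since $\p D$ is smooth, the spectral theorem, elliptic regularity and interpolation give $\|\p_x^ie^{w\Delta}\|_{L^2\to L^\infty}\le Cw^{-(1+|i|)/2}$. Hence, for all $w>0$ and all multi-indices $i,j$,
\begin{equation}\label{hk2}
|\p_x^i\p_y^jp^D_w(x,y)|\le C_{ij}\,w^{-1-(|i|+|j|)/2}\qquad(x,y\in D).
\end{equation}
For $s<s'<t$, the field $H=X^s-X^{s'}$ solves $\p_tH=\Delta H$. Integrating \eqref{hk2} over $w\ge2(t-s')$ gives
\begin{equation}\label{hk3}
\Var\p_x^iH(t,x)\le C_i\,(t-s')^{-|i|}\qquad(|i|\ge1).
\end{equation}
The bounds \eqref{hk1}--\eqref{hk3} are scale invariant, so they hold in $D/r$ with the same constants. The last two also hold in $\R^2$.

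To obtain \eqref{var}, note that as $y\to x$
$$
2\pi\int_0^{2r^2}p_w(x-y)\,dw=\log\frac r{\kappa|x-y|}+o(1)
$$
for a numerical constant $\kappa$. Subtract this from the definition of $R$ and use \eqref{hk1}.

\subsection{Supersolutions of the heat equation}

\begin{prop}\label{super}
Let $I$ be an open interval. All functions below are continuous on $I\times D$, and $\LL$ acts in the sense of distributions.
\begin{enumerate}
\item[i.] Suppose that $\LL f_i\ge\nu_i\ge0$ for $i=1,2$. If $\Phi$ is smooth, concave and nondecreasing in each variable, then $\LL\Phi(f_1,f_2)\ge\sum_i\p_i\Phi(f_1,f_2)\,\nu_i$.
\item[ii.] If $f\ge0$ and $\LL f\ge\nu\ge0$, with $\nu$ carried by $I\times D$, then $f\ge G\nu$ on $I\times D$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), mollify, apply the chain rule, drop the gradient term by concavity, and pass to the limit using locally uniform convergence. Item (ii) follows from the Riesz decomposition of nonnegative superparabolic functions \cite[Part 1, Chapter XVII]{Do}.
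\end{proof}

\subsection{Gaussian facts}

\begin{prop}\label{gauss}$\,$
\begin{enumerate}
\item[i.] An event determined by $W$ and invariant under shifts by all smooth compactly supported functions has probability $0$ or $1$.
\item[ii.] Let $f$ be a function of $(X(t))_{t\le t_0}$, let $g$ be a function of $(X(t))_{t\ge t_0+k}$, and put $\varpi=e^{-\Lambda k}$. Then
$$
|\Cov(f,g)|\le\varpi\|f\|_{L^2}\|g\|_{L^2}\qquad\text{and}\qquad\E|fg|\le\|f\|_{L^{1+\varpi}}\|g\|_{L^{1+\varpi}} .
$$
\end{enumerate}
\end{prop}

\begin{proof}
Item (i) is the zero-one law for shifts by a dense subspace of the Cameron--Martin space \cite[Section 2.5]{Bo}. For (ii), the Fourier modes of $X$ are independent stationary Ornstein--Uhlenbeck processes with rates at least $\Lambda$. By the Markov property, the two bounds are the spectral gap and Nelson's hypercontractive inequality \cite{Ne}.
\end{proof}

\end{document}
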